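# Persistent Pulse Propagation in an Array of Quartic Oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations show that a kick given to one mass of a chain of purely quartic springs produces two narrow pulses whose speed grows with the kick. We prove that these pulses last forever. For every initial momentum $p_0$, each pulse converges exponentially fast to an exact solitary wave. The two waves together keep more than 72% of the energy, and their speed is $\nu k^{1/4}p_0^{1/2}$ with a universal constant $0.58<\nu<0.65$. The same holds for a plane front in the square lattice. The problem has no small parameter, and a finite part of the energy stays behind in a strongly nonlinear wake. We show that the shape of the pulse contracts from bond to bond and that the wake cannot catch up.

## I. Introduction

Whether a nonlinear lattice can carry a localized packet of energy over arbitrary distances is a long-standing question. Sarmiento, Reigada, Romero and Lindenberg [1] compared harmonic, hard and soft chains after a kick to one mass. In isolated chains of 151 sites they found that the quartic chain gives the fastest and most compact pulse, and that the speed rises with the kick. They explained these trends through the dependence of frequency on energy.

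Related results fall into three groups.

1. Simulations and continuum approximations indicate that impulses in purely anharmonic chains turn into solitary waves [2–5]. Scaling then fixes the exponent in the speed law, and a binary collision approximation predicts the speed well [6].
2. Exact solitary waves exist [7,8]. They can be taken bell shaped [9], and their tails are doubly exponential [10].
3. Solitary waves are stable under sufficiently small perturbations in the near-sonic limit [11] and in a high-energy, hard-core limit [12].

None of these results shows that a kick actually produces a solitary wave, or excludes a slow decay of the pulse. A kick is far from every solitary wave. The kicked mass also rebounds and launches a second pulse less than two sites behind the first. We know of no earlier proof of solitary wave formation from a kick in this chain, and we give one here.

We use the binary collision of Ref. [6] as a comparison solution, and the integral equation of Refs. [4,10] for the wave. Refitting the wave as it moves, with exponential weights for what lies behind it, follows the stability theory of Ref. [11]. The additional ingredients are an explicit contraction estimate, a speed limit for a wake of finite energy, and bounds on the first collisions. No simulation is used. The decimals below are values of explicit elementary, error or lemniscatic functions and their integrals, evaluated by hand.

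As in Ref. [1], we write $H=\sum_nE_n$, where $E_n$ is the kinetic energy of site $n$ plus half the energy of each adjacent spring. Section II introduces the potential and the solitary wave. Section III states and proves the result, with the estimates deferred to the appendices. Section IV treats fronts in two dimensions, and Section V is a summary.

## II. Potential and Solitary Wave

We take $V(y)=ky^4/4$ on an infinite chain of unit masses. Initially everything is at rest except $\dot x_0=p_0=\sqrt{2\varepsilon}$. If $x_n(t)$ is a solution for $k=1$, then $a\,x_n(a\sqrt k\,t)$ is a solution for general $k$. It therefore suffices to treat $k=1$, $p_0=3/2$.

By symmetry $x_{-n}=x_n$. We keep the half chain $n\ge0$, in which site 0 has mass $1/2$ and the energy is $9/16$. Define
$$r_n=x_{n-1}-x_n,\qquad f_n=r_n^3,\qquad P_n=\int_0^tf_n,\qquad X_n=\int_0^tP_n .$$
The equations of motion become
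$$r_1=\tfrac32t-3X_1+X_2,\qquad r_n=X_{n-1}-2X_n+X_{n+1}\quad(n\ge2).\tag{1}$$
We write $\mathcal Jg(s)=\int_0^s(s-s')g(s')\,ds'$, and $g^\pm$ for the positive and negative parts of $g$.

An isolated collision of two equal masses is described by the lemniscatic cosine,
$$c''=-2c^3,\qquad c(0)=1,\qquad c'(0)=0,$$
whose first zero is $L=1.31103$. Let $c_+=c$ on $[-L,L]$ and $c_+=0$ elsewhere. We also use $B(\sigma)=e^{-0.98\sigma^2}$.

For a force profile $\Phi$ put $Q(x)=\int_x^\infty\Phi$ and $Y(x)=\int_x^\infty Q$. Subscripts $0$ and $B$ refer to the profiles $c_+^3$ and $B^3$. Thus $Y_0=(L-x-c)/2$ on $[0,L]$, and $y_0\equiv Y_0(0)=0.15551$.

**Lemma 1.** There are $\tau\in[1.296,L]$ and an even positive function $R$, decreasing on $\sigma>0$ with $R(0)=1$, such that $r_n=R(t-n\tau)$ is a solitary wave. With $\Phi=R^3$, $I=\int\Phi$ and $x\ge0$,
$$c_+\le R\le B,\qquad 1\le I\le1.0316,\qquad 0\le Y(x)-Y_0(x)\le0.0138,$$
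$$Y_0(x)-0.0003\le R(\tau+x)\le Y(x)\le Y_B(x)\le0.1701\,e^{-3x-1.6x^2}.\tag{2}$$

Existence is known. The bounds are proved in Appendix A. Two further tools are used throughout.

**Lemma 2 (comparison).** Let $g''+Kg=\varphi$ with $K\ge0$ and $g(0)=g'(0)=0$. Then $g=\int G(s,s')\varphi(s')\,ds'$ with $0\le G\le s-s'$ in each of these cases:

- (a) $K\le\omega^2$ on an interval shorter than $\pi/\omega$.
- (b) $K\le6.4$ on a length $0.72$, and $K\le3$ on an adjacent length $0.68$.
- (c) $K\le0.75$ on $[0,0.5]$, and $K\le2.41$ on $[0.5,2.05]$.

*Proof.* These step functions have no pair of conjugate points. Sturm's theorem gives $G\ge0$, and then $\partial_s^2G\le0$. ∎

Differences of solutions obey such equations, since $r^3-\tilde r^3=(r^2+r\tilde r+\tilde r^2)(r-\tilde r)$. We call the first factor the *stiffness* of the difference.

**Lemma 3 (precursor).** Let $X_m$ be prescribed for $s\le0$, with $|X_m|\le ae^{2.7s}$ and $a\le0.22$. Then Eqs. (1) for $n>m$ have a unique small solution decaying at $-\infty$. If two inputs differ by at most $d$, their forces $f_{m+1}$ differ by at most $3.1a^2d\,e^{5.4s}$. If $X_m$ is nondecreasing, then $0\le r_n\le X_{n-1}$ for $n>m$.

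*Proof.* The quantity $M=\sup_{n>m}|X_n|$ obeys $M\le\iint(|X_m|+3M)^3$, so $M\le0.001ae^{2.7s}$. The corresponding supremum $M'$ of differences obeys $M'\le\iint3.02a^2e^{5.4s}(d+3M')$. This is a contraction, and $M'\le0.0052d$. For monotone input the first inequality gives $M\le0.006X_m$, and one repeats this along the chain. ∎

## III. One-Dimensional Arrays

### A. Main result

**Theorem.** For every $k>0$ and $p_0>0$ there are constants $\mathcal A>0$, $t_0$ and $K$ with the following properties, where $C=\sqrt k\,\mathcal A/\tau$.

1. The pulse converges to an exact solitary wave:
$$\sup_{n\ge0.97Ct}\big|r_n(t)-\mathcal A R\big(\tau[C(t-t_0)-n]\big)\big|\le Ke^{-0.04Ct}.$$
The same holds for the velocities. A mirror image travels to the left.
2. The speed is $C=\nu k^{1/4}p_0^{1/2}$, with a universal $\nu\in(0.58,0.65)$.
3. The energy $\sum_{|n|\ge0.97Ct}E_n$ converges to $\phi\varepsilon$, with a universal $\phi>0.72$.

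In particular, the mean distance $\langle x\rangle=\sum|n|E_n/\varepsilon$ studied in Ref. [1] satisfies $\liminf\langle x\rangle/t\ge0.41k^{1/4}p_0^{1/2}$. Also $\max_nE_n$ stays bounded away from zero. In the harmonic chain it decays as $t^{-2/3}$.

### B. From one bond to the next

Suppose $r_n(t_n)=A_n>0$ and $\dot r_n(t_n)=0$. Use the time $s=A_n(t-t_n)$ and measure lengths in units of $A_n$. We call $(t_n,A_n)$ a *crest with defect $e$* if, in these units and for all $\sigma\ge0$,
$$|P_n(0)-I/2|\le e,\qquad|X_n(-\sigma)-Y(\sigma)|\le0.9e,\qquad|X_n(-\sigma)|\le0.2e^{-2.7\sigma}.$$
The *fitted wave* is the solitary wave with the same crest. Put $\kappa(\sigma)=3.03B^2+0.04\sigma^2$.

**Proposition 1.** Let bond $n\ge2$ have a crest with defect $e\le0.017$. In its units, suppose that the rear error $h=f_{n-1}-\Phi(\tau+s)$ satisfies on $[0,1.37]$
$$\kappa\,\mathcal J|h|\le\chi\min(s,1),\qquad\chi\le0.015,\qquad\mathcal Jh^+\le0.008+0.016s^5.\tag{3}$$
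Then bond $n+1$ has a crest $(T,\lambda)$ with defect $0.46e+0.61\chi$, and:

1. $|\lambda-1|\le1.18(e+\chi)$ and $|T-\tau|\le2.2e+0.87\chi$.
2. $|f_n-\Phi|\le F\min(s,1)$ on $[0,T]$, where $F=0.3e+1.02\chi$.
3. At time $T$, the strain $r_n$ differs from that of the new fitted wave by at most $\mathcal J|h|(T)+2.35e+0.52\chi$. The velocity $\dot x_{n-1}$ differs by at most $\int_0^T|h|+1.31e+0.03\chi$.

The proof is in Appendix B.

### C. The wake

Let $\rho_j$ be the difference between $r_j$ and its value in the wave fitted at crest $j+1$. The *wake energy* at $t_n$ is the energy of all sites and bonds with index at most $n-2$. Put $\mu=1.45$.

**Proposition 2.** For every $n\ge4$:

1. Bond $n$ has a crest with defect $e_n$, and (3) holds with $\chi=\chi_n$.
2. The wake energy at $t_n$ is at most $W_n$, and $t_{n+1}-t_n\le1.411$.
3. $|\rho_{n-1}(t_n+s)|\le\zeta_ne^{\mu s}$ for $s\ge0$, as long as the right side is at most $0.37$.

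The constants are as follows, with $\theta_n=0.9^{\,n-10}$.

| $n$ | 4 | 5 | 6 | 7 | 8 | 9 | $\ge10$ |
|---|---|---|---|---|---|---|---|
| $\zeta_n$ | .146 | .135 | .125 | .115 | .104 | .092 | $.08\,\theta_n$ |
| $e_n$ | .0166 | .0155 | .0139 | .0122 | .0105 | .0089 | $.0074\,\theta_n$ |
| $\chi_n$ | .0128 | .0110 | .0094 | .0080 | .0066 | .0053 | $.0042\,\theta_n$ |
| $W_n$ | .1085 | .1166 | .1233 | .1289 | .1335 | .1371 | .155 |

Appendix C proves the induction step. Appendix D shows that the kick leads to the first column.

### D. Proof of the theorem

By Propositions 1 and 2, both $A_{n+1}/A_n-1$ and $A_n(t_{n+1}-t_n)-\tau$ are $O(0.9^n)$. Hence
$$A_n=\mathcal A+O(0.9^n),\qquad t_n=t_0+n/C+O(0.9^n).$$

Let $t_n\le t\le t_{n+1}$. Bonds $j\ge n$ are within $O(0.9^n)$ of the limiting wave, by Appendix B and Lemma 3. For $j<n$, item 3 of Proposition 2 gives $|\rho_j|\le K\,0.9^n\,8.6^{\,n-j}$ as long as this is small. For $j\ge0.97n-O(1)$ the bound is $O(e^{-0.04n})$. Integrating the forces gives the same estimate for the velocities. This proves item 1.

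The limiting wave has energy at least $9/16-0.155>0.72\times9/16$, which proves item 3. By Lemma 1 the wave of unit amplitude has energy between $0.499$ and $0.517$. Therefore $0.942\le\mathcal A\le1.031$, and $\nu=\sqrt{2/3}\,\mathcal A/\tau$ lies in the stated range. Universality follows from the scaling in Section II. ∎

## IV. Two-Dimensional Isolated Arrays

Consider the square lattice of Ref. [1], with transverse displacements $z_{n,j}$ and purely quartic springs. Give every site of the line $n=0$ the momentum $p_0$. Then $z_{n,j}=x_n$ solves the equations of motion, because the springs parallel to the line stay unstretched.

The theorem therefore applies row by row. Two fronts of fixed width travel forever at speed $C$ and carry more than 72% of the energy per unit length. The argument says nothing about a point kick in two dimensions.

## V. Conclusions

The enhanced propagation seen in isolated quartic chains is permanent. A single kick of any strength creates two pulses that converge to exact solitary waves and keep most of the energy. The rebound of the kicked mass drains some energy from them, but the total loss is finite because the wake is slower.

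Our constants are not sharp. We have not determined the fate of the wake, and we have not treated heat baths or springs with a harmonic part.

## Appendix A: Bounds on the Solitary Wave

Let $\mathcal K$ be the closed convex subset of $L^1$ consisting of even profiles that are nonincreasing on $\sigma\ge0$ and satisfy $c_+^3\le\Phi\le B^3$. Given $\Phi\in\mathcal K$, define $\tau$ by $\int\Lambda\Phi=1$, where $\Lambda=(\tau-|\sigma|)^+$. The two extreme profiles give $1.296\le\tau\le L$.

On $[0,\tau]$ solve
$$R''+2R^3=\varphi\equiv\Phi(\tau-\sigma)+\Phi(\tau+\sigma),\qquad R(0)=1,\quad R'(0)=0.$$
For $\sigma>\tau$ put $R=\min\{R(\tau),\Lambda*\Phi\}$, and extend evenly. We claim that $R^3\in\mathcal K$.

Let $\varphi_B$ be $\varphi$ with $B^3$ and $1.296$ in place of $\Phi$ and $\tau$. As long as $R\le B$, Lemma 2(b) gives
$$c\le R\le c+\mathcal J\varphi\le c+Y_B(1.296-\sigma).$$
For $\sigma\le0.4$ we have $\mathcal J\varphi_B\le0.0142\sigma^2$. Also $B-c\ge0.017\sigma^2$ there, because $c\le e^{-\sigma^2}$.

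For larger $\sigma$, the margin $D=B-c-Y_B(1.296-\sigma)$ takes these values:

| $\sigma$ | .4 | .5 | .6 | .7 | .8 | .9 | 1.0 | 1.1 | 1.2 | $L$ |
|---|---|---|---|---|---|---|---|---|---|---|
| $10^3D$ | 0.9 | 1.1 | 1.4 | 1.9 | 2.7 | 3.9 | 5.4 | 6.8 | 7.7 | 7.5 |

On this range $D''=B''+2c^3-B^3(1.296-\sigma)\le0.1$. Linear interpolation therefore gives $R\le B-0.0025\sigma^2$ on $[0,\tau]$.

Next, $R'\le c'+\int_0^\sigma\varphi\le0$, since the middle expression is convex and is nonpositive at both ends. Finally, $\Lambda*\Phi(\tau+x)\le Y_B(x)\le B(L+x)$. This proves the claim.

The map $\Phi\mapsto R^3$ is continuous, and $\mathcal K$ is compact by Helly's theorem. Schauder's theorem gives a fixed point. There $R$ and $\Lambda*\Phi$ have the same second derivative on $[0,\tau]$ and the same data at 0, so $R=\Lambda*R^3$ everywhere. This is the traveling wave equation.

Integrating the bounds on $R$ gives those on $I$ and $Y$. Equation (2) follows from $R(\tau+x)=Y(x)-2Y(\tau+x)+Y(2\tau+x)$.

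## Appendix B: Proof of Proposition 1

Define
$$d_0=P_n(0)-I/2,\qquad d_1=X_n(0)-Y(0),\qquad b(\sigma)=\lambda^{-1}r_{n+1}(T-\sigma/\lambda),$$
$$\Delta_a=f_n-\Phi,\qquad\Delta_b=b^3-\Phi,\qquad a_j=\int_0^T\sigma^j\Delta_a,\qquad b_j=\int_0^\infty\sigma^j\Delta_b .$$
Put $\alpha=|\lambda-1|$, $\delta=|\lambda T-\tau|$ and $\delta'=|T-\tau|$. Let $\hat e$ be the larger of $\int|\Delta_b|$ and $\int\sigma|\Delta_b|/0.9$.

Interpolate the data, namely $X_n$ on $s\le0$ and $h$, linearly between the exact wave and the given ones. The next crest is a nondegenerate maximum, so it moves continuously. Along this path we assume the following, and recover each with strict inequality:

- $\alpha\le0.038$, $\ \delta,\delta'\le0.053$, and $\hat e\le0.0175$.
- The stiffnesses of $r_n-R$ and $b-R$ during the step are at most $\kappa$.
- The stiffness of $\beta=r_{n+1}-R(s-\tau)$ is at most $\min(0.2+3s^2,3.2)$.
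- The new crest satisfies the decay condition on $X_{n+1}$.

Lemma 2(b) then applies to all three differences.

**The falling bond.** Lemma 3 gives $|\beta(0)|\le0.915e$ and $|\beta'(0)|\le1.043e$. The homogeneous solution with data $(1,0)$ lies between $1-0.2s^2-0.5s^4$ and 1. Bond $n+2$ contributes at most $0.011e\,\exp[5.4(s-T)]$ to $\beta$. With $\hat F=\sup|\Delta_a|/\min(s,1)$, it follows that
$$|\beta|\le e(0.92+1.14s)+\hat Fs^3/6 .$$
Lemma 2 now gives $r_n-R=\int Gh+u$, where
$$|u|\le e\,(0.092s^2+0.038s^3+0.23s^4+0.171s^5)+\hat F\Big(\frac{s^5}{600}+\frac{s^7}{84}\Big).\tag{B1}$$
Multiplying by $\kappa$ yields $\hat F\le\chi+0.29e+0.018\hat F$, so $\hat F\le F$.

Split $\Delta_a=\Delta^h+\Delta^e$ according to the two terms of $r_n-R$. Then $|\Delta^e|\le(0.3e+0.02\chi)\min(s,1)$.

**The rising bond.** The difference $b-R$ has zero data at $\sigma=0$. Its forcing has four parts.

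1. The error $\Delta_a$ contributes at most $0.57F\sigma^2$.
2. The shift $\Phi(\lambda T-\sigma)-\Phi(\tau-\sigma)$ contributes at most $\delta(0.27\sigma^3+0.003)$. This uses the monotonicity of $\Phi$ and $Q\le Q_B$.
3. The change of scale involves $m(y)=3R^2(R+yR')$. From $|R'|\le1$ and $R\le B$ we get $m\ge-0.28$. From $R'\le c_+'+Q_B(1.296-y)$ on $[0,L]$, and the same bound with $-1$ in place of $c_+'$ beyond, we get $m\le4.6(0.75-y)^+$ for $y\le1.42$. The two signs act oppositely because $G\ge0$. The contribution is at most $\alpha(0.16\sigma^2+0.03\sigma^6)$.
4. Bond $n+2$ contributes at most $0.021\hat e\sigma$, by Lemma 3.

For $\sigma>\lambda T$, compare first with the old fitted wave by Lemma 3, and then compare the two fitted waves. This tail of $|\Delta_b|$ has mass at most $0.023e+0.012\delta+0.007\alpha$. Its integrals against $\sigma$, $|\sigma-\tau|$ and $|\sigma-\tau/2|$ are at most $1.6$, $0.3$ and $0.95$ times that bound.

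The moments $\int_0^{1.37}\kappa\sigma^j$ for $j=0,1,2,3,4,6,7$ are $1.940$, $0.789$, $0.498$, $0.392$, $0.353$, $0.366$ and $0.402$. The integrals $S_i=\int\omega_i|\Delta_b|$ are therefore bounded by linear forms with these coefficients:

| | $\omega_i$ | $\delta$ | $\alpha$ | $F$ | $\hat e$ | $e$ |
|---|---|---|---|---|---|---|
| $S_1$ | $1$ | .125 | .099 | .285 | .017 | .023 |
| $S_2$ | $\sigma$ | .118 | .087 | .224 | .011 | .037 |
| $S_3$ | $\lvert\sigma-\tau\rvert$ | .054 | .047 | .150 | .012 | .007 |
| $S_4$ | $\lvert\sigma-\tau/2\rvert$ | .048 | .034 | .078 | .005 | .022 |

**The crest conditions.** Put $\hat I=I-Q(\tau)\ge0.9999$ and $Z_1(x)=\int_x^\infty\sigma\Phi$. The conditions $\dot r_{n+1}=0$ and $r_{n+1}=\lambda$ read
$$P_n(T)=\hat I+d_0+a_0+Q(\tau)-Q(T)=\lambda^2(\hat I+2b_0-\nu_0),$$
$$TP_n(T)+Z_1(T)+d_1-a_1=\lambda\,[\tau\hat I+Z_1(\tau)+2b_1-\nu_1].$$
The errors from bond $n+2$ satisfy $|\nu_0|\le0.021\hat e$ and $|\nu_1|\le0.004\hat e$. Solving for $\lambda$ and for $\lambda T$ gives
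$$\alpha\le0.529\,(e+0.87F+2.03\hat e+0.011\delta'),$$
$$\delta\le1.037\,(2S_3+0.936e+0.803F+0.032\hat e+0.014\delta'+0.002\alpha).$$
Eliminating $\lambda$ and expanding the square roots gives
$$T-\tau=\hat I^{-1}\big[-(d_1+\tfrac\tau2d_0)+(a_1-\tfrac\tau2a_0)+(2b_1-\tau b_0)\big]+\mathcal R,\tag{B2}$$
$$|\mathcal R|\le0.06(e+0.87F+2.03\hat e)+0.018\hat e+0.022\delta'+0.002\alpha .$$
Hence $\delta'\le1.556e+0.3F+2S_4+|\mathcal R|$.

These inequalities have nonnegative coefficients. Substitution shows that
$$\hat e=0.46e+0.61\chi,\quad\alpha=1.18(e+\chi),\quad\delta=1.7e+1.51\chi,\quad\delta'=2.2e+0.87\chi$$
is a strict supersolution. It therefore bounds the actual values.

**Recovering the assumptions.** The numerical ranges follow at once. The stiffness of $\beta$ is controlled by $R\le B$ and the bound on $|\beta|$.

For the other two stiffnesses, an upward deviation $\rho$ is allowed if $3B\rho+\rho^2<0.03B^2+0.04\sigma^2$. This holds for the sum of the four contributions above. It also holds for $\mathcal Jh^++|u|$, by (3) and (B1).

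Finally, $|X_{n+1}(-\sigma)-Y(\sigma)|\le\min(0.0155,\,0.075e^{-2.7\sigma})$ in the new units. With (2), this gives the decay condition.

**What is left behind.** Integrate the equation for $r_n$ twice and insert (B2):
$$r_n(T)-\lambda R(\tau)=\mathcal Jh(T)+d_1+\tfrac\tau2d_0-\int(2T-\tfrac\tau2-\sigma)\Delta_a+\int(\tau-\sigma)\Delta_b+\mathcal R' ,$$
where $|\mathcal R'|\le I|\mathcal R|+\alpha|b_1|+0.045e+0.005\chi$.

The part $\Delta^h$ opposes $\mathcal Jh$. Indeed,
$$0\le\int_{s'}^T(2T-\tfrac\tau2-\sigma)\,\kappa\,G(\sigma,s')\,d\sigma\le T-s',$$
so the two together are at most $\mathcal J|h|(T)$. The remaining terms total at most $2.35e+0.52\chi$.

Likewise $\int_0^s\Delta^h=\int_0^s\vartheta h$ with $0\le\vartheta\le0.79$. The velocity error is $d_0+\int(h-\Delta_a)$, up to at most $0.021e+0.011\delta'+0.002\alpha$. This proves item 3. ∎

## Appendix C: Control of the Wake

We assume the bounds of Proposition 2, and the auxiliary bounds below, up to some time, and improve them strictly. If that time falls inside a step, we apply Proposition 1 with $h$ continued by zero. The start at $n=4$ is in Appendix D.

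Unindexed constants refer to step $n$. We put $j=n-1$ and $s=t-t_n$. Let $R_j$ be the fitted strain on bond $j$, and write
$$h_j=(R_j+\rho_j)^3-R_j^3=\rho_j^3+g_j .$$
The bounds below give $|\rho_j|\le Z\le1.01\zeta e^{\mu s}$. By (2), both $\int_0^\infty|g_j|$ and $\mathcal J|g_j|(1.42)$ are then at most
$$\Gamma=0.02\zeta+0.38\zeta^2 .$$

**Energy.** During the step put $q(t)=\int_t^{t_{n+1}}f_n$. It is nonnegative by (B1) and (2). Let $\mathcal W$ be the energy of sites and bonds up to $n-2$, plus $r_j^4/4+(\dot x_j-q)^2/2$. Then
$$\dot{\mathcal W}=-f_j\,q,\tag{C1}$$
and $\mathcal W(t_{n+1})$ is the next wake energy.

Subtract the same identity for the fitted wave, whose wake energy is unchanged by a step. We have $-h_j\le3R_j^2Z-3R_jZ^2+Z^3$. In crest units, $q\le Q_B+F\int_s^{1.37}\min(\sigma,1)\,d\sigma$. There are three contributions:

- The initial strain gives at most $0.0055\zeta+0.043A_n^2\zeta^2+0.22\zeta^3$.
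- The integral of $-h_jq$ gives at most $0.0072\zeta-0.05A_n^2\zeta^2+1.47\zeta^3$.
- The initial velocity term and the change of $q$ give at most $3e^2+0.0003\zeta$.

So one step raises the wake energy by at most
$$0.013\zeta+3e^2+1.7\zeta^3 .\tag{C2}$$
Summing (C2) gives the row $W_n$ of the table. It reaches $0.1399$ at $n=10$ and stays below $0.155$. Inside a step the bound is larger by at most $0.00025$. Thus $2\mathcal W\le v^2$ up to time $t_{n+2}$, where
$$v=\sqrt{2W_{n+2}+0.0005}.$$
For $n\ge10$ this holds at all times.

At the crest, the energy outside the wake lies between $0.482A_n^4$ and $0.52(1+1.985d_0)A_n^4$. Hence $0.93\le A_n\le1.04$. The dependence of $1/A_n$ on $d_0$ cancels the term in $d_0$ of (B2) to within $0.05e$. Therefore
$$1.19\le t_{n+1}-t_n\le\bar T=(1.312+1.6e+0.87\chi)\Big(\frac{0.52}{9/16-W_n}\Big)^{1/4}.\tag{C3}$$

**Growth of one strain.** Put
$$\xi=\int_0^s\rho_j^3,\qquad u=\dot\rho_j+\xi,\qquad z=(\rho_j^4+2\xi^2)^{1/4}\ge|\rho_j| .$$
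Then $z^3\dot z=\rho_j^3u$. At $s_*=\mu^{-1}\ln(0.37/\zeta)$ we have $|\xi|\le0.0117$ and $z\le0.372$.

Up to the tail of the fitted wave, $u=\dot x_{j-1}-b$, where $b$ is the velocity error of site $j$ minus $\xi$. By the last paragraph of Appendix B, during the step
$$|b|\le1.42e+\Gamma+2\zeta^3 .$$
Here $2\zeta^3$ bounds $\int\vartheta|\rho_j|^3$. From the end of the step until $s_*+0.86$, bond $n$ adds at most $\Gamma+0.003$.

Now $\dot x_{j-1}^2+r_j^4/2\le v^2$, and $R_j\le0.013$ after $s_*$. The triangle inequality gives
$$u^2+\rho_j^4/2\le\bar v^2,\qquad\bar v=v+1.42e+2\Gamma+2\zeta^3+0.005 .$$
The function $\rho^3(\bar v^2-\rho^4/2)^{1/2}$ increases for $\rho^4\le1.2\bar v^2$. Consequently
$$\dot z\le(\bar v^2-z^4/2)^{1/2}\qquad\text{while }z^4\le1.2\bar v^2.\tag{C4}$$

Let $Z=\zeta e^{\mu s}$ before $s_*$. After $s_*$ let $Z$ solve (C4) with equality, starting from $0.372$. Then $\ddot Z=-Z^3$, so $\int Z^3$ and $\mathcal JZ^3$ are explicit. The bound (C4) lasts at least until
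$$s_1=s_*+(1.134\sqrt{\bar v}-0.374)/\bar v ,$$
and at that time
$$\int_0^{s_1}Z^3\le0.368\bar v+0.004,\qquad\mathcal JZ^3\le J_1=0.088\sqrt{\bar v}+0.005 .$$
Before $s_1$ we have $\mathcal JZ^3\le J_1e^{\mu(s-s_1)}$.

Insert $|h_j|\le(R_j+Z)^3-R_j^3$ into (3), using (2), $\dot Z\le\bar v$ and the lower bound on $A_n$ from the energy. The quotient defining $\chi$ is largest near crest time $0.55$. Its bound there is about $0.019x+0.222x^2+1.31x^3$, with $x=\zeta/A_n$. Its maximum is below the tabulated $\chi_n$. The last condition in (3) holds as well. At the endpoint, for $n=4$, it reads $0.079<0.085$.

The table satisfies $e_{n+1}\ge0.46e_n+0.61\chi_n$. This proves items 1 and 2 of Proposition 2.

**Delay of the next strain.** Let $y=t-t_{n+1}$. Let $D(y)$ be the velocity error of site $j$ at $y=0$, plus the later impulse error of bond $j$. Then $\rho_n$ obeys a linear equation with $K\le6(R_n+|\rho_n|)^2$, driven by $\dot D$ and by the force error of bond $n+1$.

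For $y\le10$, and while $\zeta_{n+1}e^{\mu y}\le0.37$, we have $\mathcal JK<1$. The homogeneous solutions with data $(1,0)$ then lie in $[0,1]$. One integration by parts gives
$$|\rho_n(y)|\le|\rho_n(0)|+\int_0^y|D|+1.11e_{n+1}y+Fy^3/4 .\tag{C5}$$

By item 3 of Proposition 1,
$$|D|\le\beta_0+\int_0^sZ^3,\qquad\beta_0=1.42e+0.04\chi+\Gamma .$$
At $s_1$ this is at most $D_1=0.368\bar v+0.004+\beta_0$.

After $s_1$ we use the energy again. In the range considered $|\dot x_j|\ge|D|-0.022$, and so
$$|\dot D|\le[2(v^2-\dot x_j^2)]^{3/4}\le1.92\,v\,(v+0.022-|D|)^{1/2}.$$
The resulting bound increases with the length of the step, so we take that length to be $\bar T$. Put $y_1=s_1-\bar T$, $\hat y=\min(y,y_1)$ and $x=y-\hat y$. Then $|\rho_n(y)|\le\Psi(y)$, where
$$\begin{aligned}\Psi={}&2.45e+0.55\chi+\Gamma+1.11e_{n+1}y+Fy^3/4+\beta_0\hat y+J_1e^{\mu(\hat y-y_1)}\\&+D_1x+0.96v\,(v+0.022-D_1)^{1/2}x^2-0.3072v^2x^3 .\end{aligned}$$
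For the tabulated constants, maximizing over the required range of $y$ gives:

| $n$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| $v$ | .497 | .508 | .517 | .524 | .529 | .533 | .557 |
| $\bar v$ | .554 | .559 | .563 | .564 | .564 | .563 | .582 |
| $y_1$ | .094 | .144 | .195 | .252 | .322 | .408 | .489 |
| $\max\Psi e^{-\mu y}$ | .1347 | .1246 | .1141 | .1034 | .0917 | .0795 | .0715 |
| $\zeta_{n+1}$ | .135 | .125 | .115 | .104 | .092 | .080 | .072 |

In the columns $n=8,9$ we have used the partial sums $W_{10}=0.1399$ and $W_{11}=0.1420$ of (C2).

For $n>10$, keep $v$, $\bar v$ and $\bar T$ from the last column. The main part of $\Psi$ is then translated in $y$ by exactly the same amount as $\zeta_{n+1}e^{\mu y}$. The remaining terms scale with $\theta_n$, and their sum times $e^{-\mu y}$ decreases in $y$. So the last column covers all larger $n$.

For $y>10$, estimate the term $K\rho_n$ directly. This adds $2\mathcal J|h_n|\le2\Gamma y+0.015\,\zeta_{n+1}e^{\mu y}$ to (C5). In that range the main part is below $0.9\,\zeta_{n+1}e^{\mu y}$, and the polynomial terms are below $10^{-3}\zeta_{n+1}e^{\mu y}$. This completes the induction step. ∎

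## Appendix D: The First Collisions

Bounds that depend on one another are again established together, by continuity in time.

**1. The first compression.** Without bond 2, the strain would be $r^0=1.5^{1/4}c\big(1.5^{3/4}(t-m_0)\big)$, with $m_0=0.96726$. Before $m_0$ we have $X_1\le0.17t^5$, so $\int f_2<0.0002$. By Gronwall's inequality and Lemma 2, this changes the impulse of the first compression by less than $0.0002$.

For $s=t-m_0\ge0$, until $r_1$ vanishes, convexity gives $X_1\le0.116+0.892s$. Apart from the small term just noted, Lemmas 2 and 3 give
$$0\le r_1-r^0\le(0.116+0.892s)^5/15.9,\qquad r^0\le1.5(m_0-s)^+ .$$
The excess of $r_1^3$ is then bounded by beta integrals, whose sum is below $0.0032$.

Let $I_1$ and $m_1$ be the impulse and centroid of this compression. The identity $\frac d{dt}[(\frac32-3P_1)^2+\frac32r_1^4]=6f_1P_2$ gives
$$(3I_1-\tfrac32)^2=\tfrac94+6O_1,\qquad O_1=\int f_1P_2\ge0 .$$
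Hence $1\le I_1\le1.0034$, $\ O_1\le0.0052$ and $0.9671\le m_1\le0.9695$.

**2. Rise to a crest.** We treat $n=2$ and $n=3$ together.

- For $n=2$, let $N=\mathcal Jf_1^-$, and let $\hat Q$ be the remaining impulse of the first compression.
- For $n=3$, let $N=0$, $I_2=P_2(t_3)$ and $\hat Q=I_2-P_2$. Let $m_2$ be the centroid of $f_2$ up to $t_3$.

Let $t_n$ be the first critical point of $u=r_n+N$, and put $A_n=u(t_n)$. We have $u''+2u^3\ge0$, except for a negative impulse below $3\times10^{-5}$ when $n=3$. So $u'^2+u^4$ increases, and $u(t_n-\sigma)\ge A_nc_+(A_n\sigma)$. Thus
$$P_n(t_n)=A_n^2(\tfrac12+\eta),\qquad X_n(t_n)=A_n(y_0+\eta'),$$
where, to within $10^{-4}$, $\eta$ and $\eta'$ are the mass and first moment of a nonnegative excess force.

With $U=I_{n-1}(t-m_{n-1})-2X_n$ one finds
$$(U'^2+u^4)'=4U'(u^3-r_n^3)+4u^3(P_{n+1}-\hat Q).$$
Put $O_{n-1}=\int f_n\hat Q$. For $n=2$ this agrees with the earlier definition. Integration and the crest conditions give
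$$|A_n^4-I_{n-1}^2+4O_{n-1}|\le0.0005,\qquad A_n^2(1+2\eta)=I_{n-1}+P_{n+1},\tag{D1}$$
and $t_n-m_{n-1}=A_n(L+2\eta')/I_{n-1}$ to within $10^{-4}$. Here $P_{n+1}\le0.0007$. The polynomial bounds on $X_n$ in steps 1 and 3 give
$$\eta'\le\eta+X_n(t_n-1/A_n)/A_n\le\eta+0.0012 .$$

These formulas also show that the critical points exist. If there were none before $t=2.3$, respectively $t_2+1.34$, continue $u$ from there by the free equation. The formulas would place its crest before that time, a contradiction.

For $n=2$ we obtain $0.9964\le A_2\le1.0002$, $\ \eta\le0.0056$ and $1.996\le I_1+A_2^2\le2.0003$.

**3. The rebound.** Put $s=t-t_2$, $T=t_3-t_2$, $A=A_2$, $w=-r_1$ and $N=\mathcal Jf_1^-$. Define the force deficit $\gamma=A^3c^3(As)-f_2$, and let $M=\mathcal J\gamma$. From (1),
$$r_2=Ac(As)-N+2M+\mathcal Jf_3,\qquad w=\tfrac52I_1(t-m_1)-\tfrac32t+\tfrac12U-3N.\tag{D2}$$
Step 2 gives $w\le0.375+s$ for $s\le0$. Hence $N(0)\le0.0004$ and $N'(0)\le0.005$.

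As long as $-0.0003\le M\le0.012s^3+10^{-5}$, we have $w_-\le w+3[N-N(0)]\le w_+$, where
$$w_-=0.35+0.999s-0.501(1-c),\qquad w_+=0.375+1.009s-0.494(1-c)+0.012s^3 .$$
Define $N_\pm$ by $N_\pm(0)=N_-'(0)=0$, $N_+'(0)=0.005$ and
$$N_-''=\min(0.03+0.53s,\ 0.25),\qquad N_+''=\min(0.057+0.61s,\ 0.403,\ 0.723-0.4s).$$
They are a subsolution and a supersolution of $N''=w^3$ on $[0,1.34]$:

| $s$ | 0 | .125 | .25 | .375 | .5 | .75 | 1 | 1.34 |
|---|---|---|---|---|---|---|---|---|
| $N_-''$ | .030 | .096 | .163 | .229 | .250 | .250 | .250 | .250 |
| $(w_--3N_-)^3$ | .043 | .101 | .178 | .260 | .334 | .421 | .416 | .293 |
| $(w_+-3N_+)^3$ | .053 | .117 | .199 | .281 | .349 | .391 | .309 | .135 |
| $N_+''$ | .057 | .133 | .210 | .286 | .362 | .403 | .323 | .187 |

Lemma 2(a), with $K\le5.45$, gives $N_-\le N-N(0)\le N_+$. Lemma 2(b) gives $r_2\ge Ac(As)-N$. This recovers the upper bound on $M$ and shows that $\int\gamma\le0.039$.

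Next, $X_2\le s+Y_0+0.007+0.002s$. Therefore
$$f_3\le X_2^3\le0.005+0.05s+s^3 .$$
Insert this and the bounds on $N$ and $M$ into (D2). We find
$$\gamma\ge[0.016-0.16(s-0.6)^2]^+\quad(s\le1),\qquad r_2\le Ac(As)+0.38(s-1)\quad(s\ge1).$$
So $\gamma^-$ has mass at most $0.0015$, which recovers the lower bound on $M$. It follows that
$$0.959\le I_2\le0.9955,\qquad I_2-P_2\le A^2Q_0(As)+0.0015 .$$

The moments $\int s^jQ_0$ for $j=0,1,3$ are $0.1555$, $0.0370$ and $0.0074$. They give $O_2\le0.0115$. Since $Q_0$ is convex, two integrations by parts allow $N$ to be replaced by $N_+$, and
$$\ell=\int^{t_3}f_1^-\,(I_2-P_2)\le0.0345 .$$
By (C1), the wake energy at $t_3$ is at most
$$\tfrac14(2I_1-\tfrac32)^2+\ell+\tfrac12(I_1-I_2)^2\le0.0997 .$$

Step 2 and energy conservation now give $0.974\le A_3\le1$, $\eta\le0.0131$, $\eta'\le0.0143$ and $1.28\le T\le1.329$. Both $f_3$ and $\Phi$ exceed the same free profile. By Lemma 1, bond 3 therefore has a crest with defect $0.016$.

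Finally, insert $t_3-m_2=A_3(L+2\eta')/I_2$ into (D2):
$$-r_2(t_3)+A_3y_0\le N(T)+0.0025-\int(2T-0.69-s)\,\gamma\,ds\le0.237 .\tag{D3}$$

**4. The second pulse on bond 2.** Now put $s=t-t_3$, $w=-r_2$ and $N=\mathcal Jf_2^-$.

We first fix the sign of $w$ up to $s=1.41$. Let
$$\bar Y=\int_s^{1.41}(\sigma-s)f_3^+\,d\sigma,\qquad\omega=w+\bar Y .$$
Step 3 and Proposition 1 give $0.04\le\omega(0)\le0.28$ and $\omega'(0)\ge0.08$. For the latter, convexity and the bounds $N_\pm$ show that the rebound has delivered an impulse of at least $0.166$.

Also $r_1(t_3)\le-0.44$ and $\dot r_1\le0.72+\int|f_2|$, so $\mathcal Jf_1^+\le0.011$. The energy bound gives $w^2\le0.7$. Hence $\omega''+1.4\omega\ge-f_1^+$ while $\omega\ge0$. Comparison with the harmonic oscillator gives $w>0$ on $[0.4,1.41]$. Before that, $r_2\le Y_B$ and $\int f_2^+\le0.0003$.

For the upper bound, put $\Omega=\frac32-3P_1+I_2$. Then
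$$(\Omega^2+\tfrac32r_1^4)'=-6f_1(I_2-P_2).$$
At $t_3$ we have $\Omega=\dot r_1$. Therefore $\mathcal E=(\dot r_1^2+\frac32r_1^4)^{1/2}$ satisfies
$$\mathcal E(t_3)^2\le(3I_1-\tfrac32-I_2)^2+6\ell,\qquad\dot{\mathcal E}\le|f_2| .$$
Substituting in $\dot w=2P_2-P_1-P_3$ gives
$$\dot w\le0.3935+(I_2-P_3)-\tfrac43N' .$$

Bound $I_2-P_3$ using (D1) and $r_3\ge A_3c(A_3s)-N$. After $t_4$ use $r_3\ge-|\rho_3|$. Integrating from (D3),
$$w\le\iota-\tfrac43N,\qquad\iota=0.237+0.406s+0.003s^2-0.96Y_0(s).$$
Define $\bar N$ with zero data by
$$\bar N''=0.001+0.03s+0.25s^2\quad(s\le0.5),\qquad\bar N''=\min(0.31s-0.0765,\ 0.37)\quad(s\ge0.5).$$
It is a supersolution:

| $s$ | 0 | .25 | .5 | .75 | 1 | 1.25 | 1.5 | 1.75 | 2 |
|---|---|---|---|---|---|---|---|---|---|
| $(\iota-\frac43\bar N)^3$ | .0007 | .022 | .075 | .148 | .229 | .305 | .357 | .366 | .330 |
| $\bar N''$ | .001 | .024 | .078 | .156 | .233 | .311 | .370 | .370 | .370 |

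Lemma 2(c) gives $N\le\bar N$ up to $s=2.05$. If $w$ vanishes after $1.41$, then $|\dot w|\le0.72$ keeps $|f_2|<0.12$ for the rest of this interval. The comparison then continues with $|f_2|$ in place of $f_2^-$.

**5. Entry into the table.** For $n=3$ the rear error obeys $|h|\le f_2^-+Y_B^3$ and $h^+\le Y_B^3$. With $N\le\bar N$, condition (3) holds for $\chi=0.015$. Proposition 1 gives $e_4\le0.0166$, and (C3) gives $t_4-t_3\le1.392$.

In (C1), use the convex weight $q\le Q_B+F(1.37-s)$ in crest units, and replace $N$ by $\bar N$. The integral is at most $0.0079$, and the initial terms are at most $0.0008$. Hence $W_4\le0.1085$.

Finally, (C5) gives
$$|\rho_3(y)|\le\bar N(1.392+y)+0.0465+0.041y+0.005y^3<0.146\,e^{\mu y}\qquad(0\le y\le0.65).$$
The middle expression times $e^{-\mu y}$ has its maximum, $0.1456$, near $y=0.53$. This is the first column of Proposition 2. ∎
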